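\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\ba}{\mathbf a}
\newcommand{\bu}{\mathbf u}
\newcommand{\bm}{\mathbf m}
\newcommand{\bn}{\mathbf n}
\newcommand{\bG}{\mathbf G}
\newcommand{\bR}{\mathbf R}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Shifted-prime divisors and the range of Carmichael's function}
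\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\omega^*(n)$ be the number of primes $p$ with $p-1\mid n$, and let $V_\lambda(x)$ be the number of values of Carmichael's function in $[1,x]$. We prove a Poisson law for the large shifted-prime divisors of an integer and use it to show that
\[V_\lambda(x)\sim\Phi\left(\frac{\log\log x}{\log 2}\right)\frac{x}{(\log x)^{\beta}\sqrt{\log\log x}},\]
where $\beta=0.08607\ldots$ and $\Phi$ is positive, continuous and $1$-periodic. We obtain a formula of the same kind for the Erd\H{o}s--Wagstaff density of the integers divisible by a large shifted prime. We also prove that the integers with $\omega^*(n)\ge y$ have density asymptotic to $1/((\log4-1)y)$. Apart from classical tools, the proofs use one recent theorem of Hughes on primes of the form $ah+1$.
\end{abstract}

\maketitle

\section{Introduction}

For $n\in\N$, put
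\[\omega^*(n)\coloneqq\#\{p\in\PP\colon p-1\mid n\}.\]
Much of the work on this function since Prachar \cite{Pra} has concerned its moments. After the papers of Murty and Murty \cite{MM}, Ding \cite{Din}, and Fan and Pomerance \cite{FP}, Gabdullin \cite{Gab} proved that the $k$th moment up to $x$ has order $(\log x)^{2^k-k-1}$ for every $k\ge2$. Fan \cite{Fan} studied the first two moments over shifted primes and predicted the constant in the second moment over the integers. Ding and Fan \cite{DF} have since derived asymptotic formulas for all integer moments from the Elliott--Halberstam conjecture. These moments are dominated by very rare integers, and they leave open three basic questions about how shifted-prime divisors are distributed.

The first question is how many integers have the form $[p_1-1,\dots,p_k-1]$. This is essentially the range problem for Carmichael's function $\lambda(n)$, the exponent of $(\Z/n\Z)^\times$. Let $V_\lambda(x)$ be the number of integers in $[1,x]$ that are values of $\lambda$. Erd\H{o}s, Pomerance and Schmutz \cite{EPS} observed that $V_\lambda(x)\ll x/(\log x)^c$ for some $c>0$, and Friedlander and Luca \cite{FL} gave an explicit $c$. The upper bound of Luca and Pomerance \cite{LP} and the lower bound of Ford, Luca and Pomerance \cite{FLP} together give
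\[V_\lambda(x)=\frac{x}{(\log x)^{\beta+o(1)}},\qquad \beta\coloneqq1-\frac{1+\log\log2}{\log2}=0.08607\ldots.\]
The order of magnitude of $V_\lambda(x)$ is recorded as unknown in \cite[Section 5]{PP}. For the range of Euler's function, an asymptotic formula was recently announced in \cite{OA2}.

The second question concerns the density $D(y)$ of the integers that are divisible by $p-1$ for some prime $p>y$. Erd\H{o}s and Wagstaff \cite{EW} proved that $D(y)\to0$ in their work on the denominators of the Bernoulli numbers. By McNew, Pollack and Pomerance \cite[Theorem 1.2]{MPP}, these integers have upper density
\begin{equation}\label{eq:MPP}
\ll(\log y)^{-\beta}(\log\log y)^{-1/2},
\end{equation}
and Ford \cite{For} showed that this is the true order of magnitude.

The third question concerns the density $\delta_k$ of the level set $\{n\colon\omega^*(n)=k\}$. Fan and Pomerance \cite{FP} proved that these densities exist, are positive and sum to $1$, and that
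\[y^{-c\log\log y}\le\sum_{k\ge y}\delta_k\ll\frac{\log y}{y}\]
for large $y$. Fan \cite[Section 5]{Fan} obtained bounds of the same shape over shifted primes.

To answer these questions asymptotically, we need to know how often $d+1$ and $d'+1$ are both prime when $d$ and $d'$ divide the same integer. The common factor of $d$ and $d'$ may be far too large for the Bombieri--Vinogradov theorem. A method that passes this barrier appeared in OpenAI's proof of the Poisson--Dirichlet law for $p-1$ \cite{OA1}. It was developed by L\"u, Wang and Wu \cite{LWW} and by Hughes \cite{Hug}. We use one result from this line of work, namely \cite[Theorem 12]{Hug}, which is restated below as Theorem \ref{thm:Hughes}. It comes from a preprint whose author reports a Lean verification, and all three of our main theorems depend on it. The other results that we quote in proofs are long established.

In Section \ref{S:corr} we show that the events ``$d+1$ is prime'', for the large divisors $d$ of an integer, behave on average as if they were independent. The error saves a power of $\log x$, even among integers with an abnormal number of prime factors. Section \ref{S:anat} describes the integers with $2^{\omega(n)}\asymp\log x$, whose role in the range problem was identified in \cite{LP,FLP}.

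Section \ref{S:lambda} contains our main result, Theorem \ref{thm:lambda}, which states that
\[V_\lambda(x)=\left(\Phi\left(\frac{\log\log x}{\log2}\right)+o(1)\right)\frac{x}{(\log x)^\beta\sqrt{\log\log x}}.\]
Here $\Phi$ is a positive continuous function of period $1$, given by \eqref{eq:Phi}. In Section \ref{S:EW} we prove Theorem \ref{thm:EW}, which states that
\[D(y)=\left(\Psi\left(\frac{\log\log y}{\log2}\right)+o(1)\right)\frac{1}{(\log y)^\beta\sqrt{\log\log y}}\]
for another such function $\Psi$. An oscillating factor also occurs in the work of Green and Sawhney \cite{GS} on the permutation analogue of the multiplication table problem.

Section \ref{S:tail} treats the level sets. There we prove Theorem \ref{thm:tail}, which states that
\[\sum_{k\ge y}\delta_k\sim\frac{1}{(\log4-1)\,y}.\]
The last section lists some consequences and some questions that remain open.

\medskip
\noindent{\bf Notation.} The letters $\ell,p,q$ denote primes, and $\PP$ is the set of primes. We write $\omega(n)$ for the number of distinct prime factors of $n$, $\tau(n)$ for the number of its divisors, $P^+(n)$ for its largest prime factor (with $P^+(1)=1$), and $v_\ell(n)$ for the exponent of $\ell$ in $n$. The $Y$-smooth part of $n$ is $\prod_{\ell\le Y}\ell^{v_\ell(n)}$, and the squarefull part is the product of those $\ell^{v_\ell(n)}$ with $v_\ell(n)\ge2$. As usual, $\Lambda$ is von Mangoldt's function, $\gamma$ is Euler's constant, and $C_2\coloneqq\prod_{\ell>2}(1-(\ell-1)^{-2})$. Probability and expectation are $\Prob$ and $\E$. Throughout, $x$ is large and
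\[L\coloneqq\log x,\qquad T\coloneqq\log\log x,\qquad z\coloneqq\exp\big(Le^{-\sqrt T}\big),\qquad\theta\coloneqq\frac1{\log2}.\]
Thus $2^{\theta T}=L$ and $\beta=1-\theta+\theta\log\theta$.

\section{Correlations between shifted-prime divisors}\label{S:corr}

The aim of this section is to compare $\chi(d)\coloneqq1_\PP(d+1)$ with its expected value. Define
\[\Sg(d)\coloneqq2C_2\,1_{2\mid d}\prod_{\substack{\ell\mid d\\ \ell>2}}\frac{\ell-1}{\ell-2},\qquad\rho(d)\coloneqq\frac{\Sg(d)}{\log(d+1)},\qquad\Delta(d)\coloneqq\chi(d)-\rho(d).\]
Note that $\rho(d)\le L^{-1+o(1)}$ for $z<d\le x$.

For large $Y$, the \emph{bands at scale $Y$} are the sets
\[\{p\colon\alpha_i<\log p\le2\alpha_i\},\qquad\alpha_i\coloneqq16^{i-1}(\log Y)^{1/12},\]
for those $i\ge1$ with $2\alpha_i\le(\log Y)^{1/4}$. If $\cT$ is a set of bands, let $\cA_\cT$ be the set of products of one prime from each band in $\cT$. Put $\Lambda_w(n)\coloneqq\prod_{\ell\le w}\frac{\ell}{\ell-1}1_{\ell\nmid n}$. The following is the second estimate of \cite[Theorem 12]{Hug}, with the parameters there taken to be $c=2$, $\vartheta=1/4$, $\kappa=1/12$ and $\nu=-1$.

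\begin{thm}[Hughes]\label{thm:Hughes}
For every $A>0$ there are $K\in\N$ and $B>0$ such that, for all large $Y$,
\[\sum_{h\ge1}\Bigg|\sum_{\substack{a\in\cA_\cT\\Y<ah+1\le2Y}}\xi(a)\big(\Lambda(ah+1)-\Lambda_w(ah+1)\big)\Bigg|\ll_A\frac{Y}{(\log Y)^A}.\]
This holds uniformly for all sets $\cT$ of $K$ bands at scale $Y$, all completely multiplicative $\xi$ with $|\xi|\le1$, and $(\log Y)^B\le w\le\exp((\log Y)^{11/12})$.
\end{thm}

We first put this in the form that we shall use.

\begin{lem}\label{lem:max}
For every $A>0$ there is $K\in\N$ with the following property. Let $Y$ be large, let $\cT$ be a set of $K$ bands at scale $Y$, and put
\[E_{Y,\cT}(h)\coloneqq\max_J\Bigg|\sum_{\substack{a\in\cA_\cT\cap J\\Y<ah+1\le2Y}}\Delta(ah)\Bigg|,\]
where $J$ runs over intervals. Then $\sum_hE_{Y,\cT}(h)\ll_AY(\log Y)^{-A}$.
\end{lem}

\begin{proof}
Write $\cL=\log Y$. Take $K$ and $B$ from Theorem \ref{thm:Hughes} with $A+1$ in place of $A$, and let $w=\cL^{\max(B,A+4)}$. For any sequence $(c_a)_{a\le2Y}$, the discontinuous integral used in \cite[\S28]{Dav} gives
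\[\max_J\Big|\sum_{a\in J}c_a\Big|\ll\int_{-Y^2}^{Y^2}\Big|\sum_ac_aa^{it}\Big|\min\left(\cL,\frac1{|t|}\right)dt+\frac1Y\sum_a|c_a|.\]
Hence Theorem \ref{thm:Hughes} with $\xi(a)=a^{it}$ proves the asserted bound with $(\Lambda-\Lambda_w)(ah+1)$ in place of $\Delta(ah)$. Proper prime powers contribute $O(Y^{2/3})$, so we may replace $\Lambda(ah+1)$ by $\chi(ah)\log(ah+1)$.

Next we replace $\Lambda_w(ah+1)$ by $\Sg(ah)$. Write $a=a'p$, where $p$ lies in the last band of $\cT$. Fix $a'$ and $h$, and put $m=a'h$ and $P=2Y/m$. Then $p$ runs over the primes of an interval $J'\subseteq[3,P]$, and we may assume that $\log P\ge\cL^{1/12}$. If $m$ is odd, then $\Lambda_w(mp+1)=\Sg(mp)=0$. If $m$ is even, the fundamental lemma of the sieve at level $P^{1/3}$ and the Bombieri--Vinogradov theorem give, uniformly in $m$ and $J'$,
\[\sum_{p\in J'}\Lambda_w(mp+1)=\sum_{p\in J'}\ \prod_{\ell\le w}\frac{\ell}{\ell-1}\prod_{\substack{\ell\le w\\ \ell\nmid m}}\frac{\ell-2}{\ell-1}+O\big(P\cL^{-A-2}\big).\]
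Each summand on the right equals $\Sg(mp)(1+O(\cL/w))=\Sg(mp)+O(\cL^{-A-2})$. Since $\sum1/a'\ll_K1$, the errors add up to $O(Y\cL^{-A-1})$. This proves the bound for $\Delta(ah)\log(ah+1)$, and partial summation in $a$ removes the logarithm.
\end{proof}

Call a prime $p$ \emph{medium} if $L^{1/15}<\log p\le L^{1/4}$, and let $n^\circ$ be the largest divisor of $n$ that has no medium prime factor. For $z/2\le Y\le x$, the bands at scale $Y$ consist of medium primes. Every permutation $\sigma$ of the medium primes extends to a completely multiplicative bijection of $\N$ that fixes the other primes. We call a function $F$ \emph{stable} if
\[F(\sigma n;\sigma d_1,\dots,\sigma d_r)=F(n;d_1,\dots,d_r)\]
for all such $\sigma$, and we call a set stable if its indicator function is. For example, $\omega(n)$, $\tau(n)$ and all functions of $n^\circ,d_1^\circ,\dots,d_r^\circ$ are stable.

A \emph{weight} is a nonincreasing function $W\colon\N\to\R_{\ge0}$, supported on $[1,x]$, with $\sum_nW(n)\le1$. We shall use the weights $1_{n\le x}/x$ and $1_{n\le x}/(2nL)$. Given an interval $I\subseteq(z,x]$, the symbol $\sum^*$ denotes a sum over tuples $\mathbf d=(d_1,\dots,d_r)$ of \emph{distinct} divisors of $n$ that lie in $I$.

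We also recall from \cite[Theorem 07]{HT} that, for $2\le u\le v$ and an absolute constant $c>0$,
\begin{equation}\label{eq:HT}
\#\{n\le X\colon\text{the $u$-smooth part of $n$ exceeds $v$}\}\ll X\exp(-c\log v/\log u).
\end{equation}

The next theorem is the basis of the paper. The idea is that $d_1$ nearly always has many medium prime factors that divide none of $d_2,\dots,d_r$. These primes can be varied while the other divisors stay fixed.

\begin{thm}\label{thm:corr}
Let $r\in\N$ and $c_r\coloneqq2^{-r}/60$. Then
\[\sum_nW(n)\frac{\kappa^{\omega(n)}}{\tau(n)^r}\sideset{}{^*}\sum_{\mathbf d}F(n;\mathbf d)\,\Delta(d_1)g_2(d_2)\cdots g_r(d_r)\ll_rL^{\kappa-1-r-c_r},\]
uniformly for $\kappa\in[1,3]$, weights $W$, intervals $I\subseteq(z,x]$, stable functions $F$ with $|F|\le1$, and $g_2,\dots,g_r\in\{\chi,\rho\}$.
\end{thm}

\begin{proof}
By partial summation it suffices to replace $W$ by $1_{n\le X}$, where $z<X\le x$, and to prove the bound $XL^{\kappa-1-r-c_r}$. By Cauchy--Schwarz, any set of $O(Xe^{-cT^2})$ integers $n\le X$ is negligible, even if each is counted $\tau(n)^{O(1)}$ times. In particular, we may restrict the sum to those $n$ for which $n/n^\circ$ is square-free.

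Take $K$ from Lemma \ref{lem:max} with $A=2r+20$. For a tuple $\mathbf d$, let $Y$ be the power of $2$ with $Y<d_1+1\le2Y$, so that $z/2\le Y\le X$. Let $u$ be the product of the medium primes that divide $d_1$ and none of $d_2,\dots,d_r$. Call the tuple \emph{good} if $u$ has prime factors in at least $K$ bands at scale $Y$, and \emph{bad} otherwise.

We start with the good tuples. Let $\nu(u)\ge1$ be the number of divisors of $u$ that lie in $\cA_\cT$ for some set $\cT$ of $K$ bands at scale $Y$. It depends only on how many prime factors $u$ has in each band. Following the idea of \cite[Lemma 14]{Hug}, we insert
\[1=\sum_{\cT}\sum_{\substack{a\in\cA_\cT\\a\mid u}}\frac1{\nu(u)}\]
and write $n=an'$ and $d_1=ah$. Then $(a,n')=1$, and $h,d_2,\dots,d_r$ divide $n'$.

Fix $Y,\cT,n',h,d_2,\dots,d_r$, and let $a$ run over the elements of $\cA_\cT$ coprime to $n'$. The divisor $ah$ is automatically different from $d_2,\dots,d_r$. Any two values of $a$ are exchanged by a permutation of the medium primes that preserves the bands and fixes each prime factor of $n'$. Therefore the coefficient
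\[\frac{\kappa^{\omega(n)}F(n;\mathbf d)\,g_2(d_2)\cdots g_r(d_r)}{\tau(n)^r\,\nu(u)}\]
of $\Delta(ah)$ does not depend on $a$. It is $O(3^{\omega(n')}\tau(n')^{-r})$. We keep this coefficient and drop the condition $(a,n')=1$. The new terms are negligible, because in each of them $an'\le X$ is divisible by the square of a medium prime.

The conditions $an'\le X$ and $ah\in I$ restrict $a$ to an interval, so the sum over $a$ is now at most $E_{Y,\cT}(h)$ in absolute value. Moreover, $n'=he$ with $e\le X/Y$. Summing over $d_2,\dots,d_r$ and $e$, we find that the good tuples contribute
\[\ll\sum_{Y,\cT}\frac{XL^2}{Y}\sum_{h\le2Y}3^{\omega(h)}E_{Y,\cT}(h).\]
Trivially $E_{Y,\cT}(h)\le2Y/h$. By Cauchy--Schwarz and Lemma \ref{lem:max}, the inner sum is at most
\[\Big(2Y\sum_{h\le2Y}\frac{9^{\omega(h)}}h\Big)^{1/2}\Big(\sum_hE_{Y,\cT}(h)\Big)^{1/2}\ll YL^{(9-A)/2+o(1)}.\]
There are $L^{1+o(1)}$ pairs $(Y,\cT)$, so the total is $O(XL^{-r-2})$.

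For the bad tuples we use an upper bound sieve. We first remove the dependence of badness on $Y$. Put $\mathcal C_j=\{p\colon2^{j/2}<\log p\le2^{(j+1)/2}\}$. The $i$th band contains $\mathcal C_{j_1+8(i-1)}$, where $j_1=\lceil2\log\alpha_1/\log2\rceil$. There are $(1+o(1))T/(24\log2)$ bands, and each of these sets $\mathcal C_j$ has reciprocal sum $\frac12\log2+o(1)$. Let $\mathcal E$ be the union of the sets $\mathcal C_{j_1+8(i-1)}$ over the bands that contain no prime factor of $u$. For a bad tuple,
\begin{equation}\label{eq:bad}
\sum_{p\in\mathcal E}\frac1p\ge\frac T{50}\qquad\text{and}\qquad p\nmid u\ \text{ for all }p\in\mathcal E.
\end{equation}
The set $\mathcal E$ is determined by $j_1$, the number of bands, and the list of fewer than $K$ omitted bands. Thus only $T^{O(1)}$ sets $\mathcal E$ arise as $Y$ and the tuple vary. We fix one of them.

By \eqref{eq:HT}, we may assume that the $z_0$-smooth part of $n$ is at most $z$, where $z_0=z^{1/T^2}$. We may also assume that no prime exceeding $z_0$ divides $n$ twice. Then $P^+(d_i)>z_0$ for every $i$. Let $q_1>\dots>q_s$ be the distinct values among the $P^+(d_i)$, and write
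\[n=mq_1\cdots q_s,\qquad d_i=e_i\prod_{j\in J_i}q_j,\qquad e_i\mid m.\]
There are $O_r(1)$ choices for $s$ and the nonempty sets $J_i\subseteq\{1,\dots,s\}$. The $q_j$ are not medium, so $u$ depends only on $e_1,\dots,e_r$.

If $b_1,\dots,b_k\le x$ are distinct positive integers and $Q\ge2$, then the number of primes $q\le Q$ for which every $b_iq+1$ is prime is $\ll_kQT^{k+1}/(\log Q)^{k+1}$, by \cite[Theorem 2.3]{HR}. Since $\log z_0=L^{1-o(1)}$, it follows that
\begin{equation}\label{eq:sieve}
\sum_{q\le Q}\ \prod_{i\le k}\big(\chi(b_iq)+L^{-1+o(1)}\big)\le QL^{-k-1+o(1)}\qquad(z_0\le Q\le x).
\end{equation}
Fix $m$ and the $e_i$, and bound each of $|\Delta(d_1)|,g_2(d_2),\dots,g_r(d_r)$ by $\chi(d_i)+L^{-1+o(1)}$. Let $k_j$ be the number of $i$ with $\min J_i=j$. Only $k_1$ of the $d_i$ involve $q_1$, and they are distinct. By \eqref{eq:sieve}, the sum of their factors over $q_1$ is at most $XL^{-k_1-1+o(1)}/(mq_2\cdots q_s)$. Among the remaining $d_i$, only $k_2$ involve $q_2$. By \eqref{eq:sieve} and partial summation, the sum of their factors over $q_2\in(z_0,x]$, with weight $1/q_2$, is at most $L^{-k_2+o(1)}$. Continuing in this way gives $XL^{-r-1+o(1)}/m$ in all.

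Finally, we sum over $m$ and over the $e_i\mid m$ that satisfy \eqref{eq:bad}, with weight $\kappa^{\omega(m)}/(m\tau(m)^r)$. At a prime $p\in\mathcal E$ with $p\parallel m$, one of the $2^r$ divisibility patterns is forbidden. The sum is therefore at most
\[\prod_{p\le x}\left(1+\frac{\kappa(1-2^{-r}1_{p\in\mathcal E})}{p}+O\Big(\frac1{p^2}\Big)\right)\ll L^{\kappa-2^{-r}/50}.\]
Hence the bad tuples contribute at most $XL^{\kappa-1-r-2^{-r}/50+o(1)}$, and the theorem follows.
\end{proof}

Let $\cB$ be the set of $n$ with $\omega(n)\le\theta T+\sqrt T$ whose squarefull part is at most $L^2$. This set is stable. Only $O(X/L)$ integers up to any $X$ fail its second condition. If $n\in\cB$, then $n/n^\circ$ is a product of at most $2T$ distinct medium primes. Consequently
\begin{equation}\label{eq:circ}
\rho(d)=(1+o(1))\rho(d^\circ)\qquad(d\mid n,\ n\in\cB,\ d>z).
\end{equation}
On $\cB$, Theorem \ref{thm:corr} yields a Poisson law.

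\begin{cor}\label{cor:Poisson}
Let $W$ be a weight and let $I\subseteq(z,x]$ be an interval.

\emph{(i)} With $F$ and the $g_i$ as in Theorem \ref{thm:corr},
\[\sum_{n\in\cB}W(n)\sideset{}{^*}\sum_{\mathbf d}F(n;\mathbf d)\,\Delta(d_1)g_2(d_2)\cdots g_r(d_r)\ll_rL^{-\beta-c_r/2}.\]

\emph{(ii)} Let $\cN\subseteq\cB$ be a stable set, let $f(n;d)\in\{0,1\}$ be stable, and put
\[N(n)\coloneqq\sum_{d\mid n,\ d\in I}f(n;d)\chi(d),\qquad\mu(n)\coloneqq\sum_{d\mid n,\ d\in I}f(n;d)\rho(d).\]
If $\mu(n)\le C$ on $\cN$, where $C$ is fixed, then for each fixed integer $j\ge0$,
\[\sum_{n\in\cN}W(n)\left(1_{N(n)=j}-e^{-\mu(n)}\frac{\mu(n)^j}{j!}\right)=o\Big(\sum_{n\in\cN}W(n)\Big)+O\big(L^{-\beta}T^{-10}\big).\]
\end{cor}

\begin{proof}
On $\cB$ we have $\tau(n)\le2^{\omega(n)}L^{o(1)}$. Since $2^r>\theta$, this gives $\tau(n)^r\theta^{-\omega(n)}\le L^{r-\theta\log\theta+o(1)}$. Part (i) follows on applying Theorem \ref{thm:corr}, with $\kappa=\theta$, to a suitable multiple of the stable function $1_\cB(n)\tau(n)^r\theta^{-\omega(n)}F$.

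For (ii), note that $r!\binom{N(n)}r=\sum^*\prod_if(n;d_i)\chi(d_i)$. By (i), we may replace the factors $\chi$ by $\rho$ one at a time. We may then drop the distinctness of the $d_i$, at a cost of $O_{r,C}(L^{-1/2})$ for each $n$. Thus
\[\sum_{n\in\cN}W(n)\left(\binom{N(n)}r-\frac{\mu(n)^r}{r!}\right)\ll_{r,C}L^{-\beta-c_r/2}.\]
The Bonferroni inequalities state that
\[\left|1_{N=j}-\sum_{0\le r<R}(-1)^r\binom{j+r}j\binom N{j+r}\right|\le\binom{j+R}j\binom N{j+R}.\]
Hence, for each fixed $R$, the sum in (ii) has absolute value at most
\[\frac{2C^{j+R}}{j!\,R!}\sum_{n\in\cN}W(n)+o\big(L^{-\beta}T^{-10}\big).\]
Now let $R$ tend to infinity slowly.
\end{proof}

\section{Integers with about $\theta\log\log x$ prime factors}\label{S:anat}

To apply Corollary \ref{cor:Poisson}, we need the distribution of the mean $\mu(n)$. It depends on the largest prime factors of $n$ and, through the function
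\[G(n)\coloneqq2^{-\omega(n)}\sum_{d\mid n}\Sg(d)=C_2\,v_2(n)\prod_{\substack{\ell\mid n\\ \ell>2}}\frac12\left(1+v_\ell(n)\frac{\ell-1}{\ell-2}\right),\]
on the smallest ones. We always have $G(n^\circ)\le G(n)$, and $G(n)\ll G(n^\circ)$ on $\cB$. Let $q_1\ge q_2\ge\cdots$ be the prime factors of $n$, listed with multiplicity. Let $\bu(n,Y)$ be the sequence $(\log q_i/\log Y)_i$, padded with zeros and viewed as an element of the sequence space $l^1$.

Let $\mathbf v_\ell$, for $\ell\in\PP$, be independent random variables with $\Prob(\mathbf v_\ell=j)$ proportional to $\theta^{\min(j,1)}\ell^{-j}$ for $j\ge0$. Put $\bm_Y\coloneqq\prod_{\ell\le Y}\ell^{\mathbf v_\ell}$. By Mertens' theorem, uniformly for $Y$-smooth $m$,
\begin{equation}\label{eq:model}
\Prob(\bm_Y=m)\sim\frac{\theta^{\omega(m)}}{m\,C_\theta(e^\gamma\log Y)^\theta},\qquad C_\theta\coloneqq\prod_\ell\left(1+\frac\theta{\ell-1}\right)\left(1-\frac1\ell\right)^\theta.
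\end{equation}
The variables $G(\bm_Y)$ increase to a limit $\bG$. All moments of $\bG$ are finite, because the $j$th moment of its factor at $\ell$ is $1+O_j(\ell^{-2})$. Also $\Prob(\bG>0)=\Prob(\mathbf v_2\ge1)>0$.

Independently of $\bG$, let $\ba=(a_1>a_2>\cdots)$ be a Poisson process on $(0,1]$ with intensity $\theta\,da/a$. The sum $|\ba|=\sum a_i$ has a continuous distribution, and $\Prob(|\ba|<1)>0$. Let $\bu=(u_1>u_2>\cdots)$ be obtained by conditioning $\ba$ on $|\ba|<1$ and inserting the extra point $1-|\ba|$. This is one description of the Poisson--Dirichlet law with parameter $\theta$.

\begin{lem}\label{lem:model}
Let $x^{1/T^3}\le Y\le x$.

\emph{(i)} For every $k$, we have $\Prob(\omega(\bm_Y)=k\mid\bm_Y^\circ)\ll T^{-1/2}$.

\emph{(ii)} If $k=\theta\log\log Y+O(1)$, then $\Prob(\omega(\bm_Y)=k)\sim(2\pi\theta T)^{-1/2}$. Conditionally on this event, $(G(\bm_Y),\bu(\bm_Y,Y))$ converges in distribution to $(\bG,\ba)$ in $\R\times l^1$.
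\end{lem}

\begin{proof}
If $S$ is a sum of independent Bernoulli variables and has variance $\sigma^2\to\infty$, the local limit theorem gives
\[\sigma\Prob(S=j)=(2\pi)^{-1/2}e^{-(j-\E S)^2/(2\sigma^2)}+o(1)\]
uniformly in $j$. Here $\Prob(\ell\mid\bm_Y)=\theta/(\ell-1+\theta)$. Applying this to the medium primes proves (i).

Fix $\eta>0$. Call a prime $\ell\le Y$ \emph{outer} if $\ell\le1/\eta$ or $\ell>Y^\eta$, and apply the local limit theorem to the other primes. It shows that
\[\sqrt{2\pi\theta T}\ \Prob\big(\omega(\bm_Y)=k\mid\mathbf v_\ell\text{ for outer }\ell\big)\]
is bounded and tends to $1$ in probability. This proves the first claim of (ii). It also shows that the conditioning changes the joint law of the outer exponents by $o(1)$ in total variation. Without conditioning, the entries of $\bu(\bm_Y,Y)$ above $\eta$ converge to those of $\ba$, by Mertens' theorem.

Without conditioning, the primes up to $Y^\eta$ contribute $O(\eta)$ on average to the norm of $\bu(\bm_Y,Y)$. The factors of $G(\bm_Y)$ at the primes above $1/\eta$ have a product whose logarithm has mean $O(\eta)$. By (i), conditioning multiplies these means by $O(1)$, as far as primes that are not medium are concerned. The medium primes contribute $O(L^{-1/2})$ to each mean, and conditioning multiplies this by $O(\sqrt T)$. Letting $\eta\to0$ finishes the proof.
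\end{proof}

Put
\[\cN_k\coloneqq\{n\le x\colon\omega(n)=k\},\qquad V\coloneqq xL^{-\beta}T^{-1/2}.\]
The Hardy--Ramanujan inequality and the Sathe--Selberg formula (see \cite{Ten}) give
\begin{equation}\label{eq:Nk}
\#\cN_k\ll\theta^{\theta T-k}V\quad(k\ge1),\qquad\#\cN_k\sim\frac{C_\theta\,\theta^{\theta T-k}}{\Gamma(\theta)\sqrt{2\pi\theta}}\,V\quad(k=\theta T+O(1)).
\end{equation}

\begin{lem}\label{lem:Nk}
Let $k=\theta T+O(1)$, and choose $n$ uniformly from $\cN_k$. Then $(G(n),\bu(n,x))$ converges in distribution to $(\bG,\bu)$. Moreover, outside an event of probability $o(1)$ we may write $n=mp$, where $p$ is a random prime and $m$ is a random integer satisfying
\begin{equation}\label{eq:dom}
\Prob(m^\circ\in\mathcal S)\ll\Prob(\bm_x^\circ\in\mathcal S)\qquad\text{for all }\mathcal S\subseteq\N.
\end{equation}
The implied constant is absolute once $x$ is large.
\end{lem}

\begin{proof}
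Among the pairs $(m,p)$ with $mp\le x$ and $\omega(m)=k-1$, choose one with probability proportional to $\log p$. An integer $n\in\cN_k$ then arises as $mp$ with weight $\sum_{p\parallel n}\log p$, and an integer $n\in\cN_{k-1}$ with weight $\sum_{p^2\mid n}\log p$. These weights never exceed $L$. For all but $O(x/L)=o(V)$ integers they equal $L+O(T)$ and $O(T)$, respectively. So the law of $mp$ is within $o(1)$, in total variation, of the uniform law on $\cN_k$.

The law of $m$ is obtained by conditioning $\bm_x$ on $\omega(\bm_x)=k-1$ and reweighting by $(m/x)\sum_{p\le x/m}\log p$. This factor is bounded, vanishes for $m>x$, and is $1+o(1)$ for $m\le x/L$. By Lemma \ref{lem:model}(ii), its conditional mean tends to $\Prob(|\ba|<1)$, and in the limit it has the effect of conditioning $\ba$ on $|\ba|<1$. Lemma \ref{lem:model}(i) now gives \eqref{eq:dom}. Finally, with probability $1-o(1)$ we have $\log p=L-\log m+O(T)$, $p>L$ and $p\nmid m$, and then $G(mp)=(1+o(1))G(m)$. This gives the limit law.
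\end{proof}

Let $\eps_1,\eps_2,\dots$ be independent and uniform on $\{0,1\}$. Write $\E_\eps$ for the expectation over these variables alone, and put $\langle\eps,b\rangle\coloneqq\sum_i\eps_ib_i$ for $b\in l^1$. The next lemma is deterministic. We shall combine it with the two preceding lemmas by means of Skorokhod's representation theorem.

\begin{lem}\label{lem:cont}
Consider a sequence of pairs $(n,Y)$ along which $Y\to\infty$, $G(n)\to g$ and $\bu(n,Y)\to b$ in $l^1$, where $b_1>b_2>\dots>0$. Let $\phi\colon\R\times\{0,1\}^J\to\R$ be bounded and measurable, and suppose that it is almost surely continuous at $(\langle\eps,b\rangle,\eps_1,\dots,\eps_J)$. Then
\[2^{-\omega(n)}\sum_{d\mid n}\Sg(d)\,\phi\left(\frac{\log(d+1)}{\log Y},1_{q_1\mid d},\dots,1_{q_J\mid d}\right)\to g\,\E_\eps\phi(\langle\eps,b\rangle,\eps_1,\dots,\eps_J).\]
\end{lem}

\begin{proof}
We may assume that $g>0$. The left side is $G(n)$ times the mean of $\phi$, where $d\mid n$ is chosen with probability proportional to $\Sg(d)$. The exponents of the primes in $d$ are then independent. For each fixed $i$, we eventually have $q_i\parallel n$, and $q_i\mid d$ with probability $1/2+o(1)$. For fixed $J'$, the primes $q_i$ with $i>J'$ contribute at most $\sum_{i>J'}b_i+o(1)$ to $\log d/\log Y$. Hence the argument of $\phi$ converges in distribution to $(\langle\eps,b\rangle,\eps_1,\dots,\eps_J)$.
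\end{proof}

\section{The range of Carmichael's function}\label{S:lambda}

We now count the values of $\lambda$. Say that a prime $\ell\mid n$ is \emph{covered} if there is a prime $p$ with $\ell^{v_\ell(n)}\mid p-1$ and $p-1\mid n$. All prime factors of $n$ are covered if and only if $n$ is a least common multiple of shifted primes $p-1$. In that case $n$ is the value of $\lambda$ at the product of these primes.

Conversely, $\lambda(m)$ is the least common multiple of the numbers $\lambda(p^a)$ with $p^a\parallel m$. Here $\lambda(2^a)$ is a power of $2$, and $\lambda(p^a)=p^{a-1}(p-1)$ for odd $p$. So if $n$ is a value of $\lambda$ and an odd prime $q\mid n$ is not covered, then $q^2\mid n$ or $q(q-1)\mid n$. It follows that
\begin{equation}\label{eq:nec}
\#\{n\le x\colon n\in\lambda(\N),\ n\text{ has an uncovered prime factor }q>z\}\ll x/z.
\end{equation}

For a finite set $S\subseteq\N$, for $J\in\N$ and for $t>0$, define
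\[\mathbf w_S\coloneqq\E_\eps\frac{1-\prod_{i\in S}(1-\eps_i)}{\langle\eps,\bu\rangle},\qquad H_J(t)\coloneqq\sum_{S\subseteq\{1,\dots,J\}}(-1)^{\#S}\,\E\exp(-t\,\bG\,\mathbf w_S).\]
Each $H_J$ is continuous. We treat the largest prime factors first.

\begin{lem}\label{lem:top}
Fix $J\in\N$, and suppose that $2^k/L\to t\in(0,\infty)$. Then the proportion of $n\in\cN_k$ for which $q_1,\dots,q_J$ are all covered tends to $H_J(t)$.
\end{lem}

\begin{proof}
Fix $\eta>0$. Let $\cN$ be the stable set of $n\in\cB$ with $\omega(n)=k$, $q_J>x^\eta$ and $G(n^\circ)\le1/\eta$. By Lemma \ref{lem:Nk}, the upper limit of the proportion of $\cN_k$ lying outside $\cN$ tends to $0$ with $\eta$.

For $S\subseteq\{1,\dots,J\}$, let $N_S(n)$ and $\mu_S(n)$ be the sums of $\chi(d)$ and of $\rho(d)$ over the divisors $d$ of $n$ that are divisible by $q_i$ for some $i\in S$. If $n\in\cN$, then $q_1,\dots,q_J$ divide $n$ exactly once. The indicator of the event that they are all covered is therefore
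\[\sum_S(-1)^{\#S}1_{N_S(n)=0}.\]
On $\cN$ we have $\mu_S(n)\le2^kG(n)/(\eta L)\ll_{t,\eta}1$. By Corollary \ref{cor:Poisson}(ii) with $W(n)=1_{n\le x}/x$, we may replace $1_{N_S(n)=0}$ by $e^{-\mu_S(n)}$ in the sum over $\cN\cap[1,x]$, with an error $o(V)$. By Lemmas \ref{lem:Nk} and \ref{lem:cont}, $\mu_S(n)$ converges in distribution on $\cN_k$ to $t\,\bG\,\mathbf w_S$. (The factor $L/\log(d+1)$ is bounded in this application, since $d\ge q_J$.) Now let $\eta\to0$.
\end{proof}

A bounded number of shifted primes is unlikely to cover all the remaining primes. However, the expected number of shifted-prime divisors changes from one scale to the next like the exponential of a random walk with mean zero. At the scales where this walk is high, there are enough of them.

\begin{lem}\label{lem:cover}
Fix $J\ge4$, and suppose that $2^k/L\to t\in(0,\infty)$. Then the proportion of $n\in\cN_k$ that are even and have an uncovered prime factor other than $q_1,\dots,q_J$ is
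\[\ll(1+1/t)J^{-1/4}+o(1),\]
with an absolute implied constant.
\end{lem}

\begin{proof}
Put $R_0=\lfloor J/2\rfloor$ and $R_1=\lfloor T^{1/3}\rfloor$. For integers $0\le s\le R_1$, let $x_s=\exp(Le^{-s})$. Let $n_s$ be the $x_s$-smooth part of $n$, let $\omega_s$ be the number of distinct primes $q>x_s$ that divide $n$, and put $X_s=s-\omega_s\log2$. Call $n$ \emph{regular} if it has a prime factor in $(z,x_{R_1}]$ and if, for every integer $R\in[R_0,R_1]$,
\begin{equation}\label{eq:reg}
\omega_R\le2R,\qquad\max_{s\le R}\frac{\log n_s^\circ}{\log x_s}\le R^3,\qquad\max_{s\le R}X_s\ge R^{1/4}-1.
\end{equation}
Regularity depends only on $n^\circ$.

We claim that the irregular integers form a proportion $O(R_0^{-1/4})+o(1)$ of $\cN_k$. One extra prime factor changes each of the three left sides in \eqref{eq:reg} by at most $1$. By \eqref{eq:dom}, it therefore suffices to prove the claim for $\bm_x$, with each inequality tightened by $1$.

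With probability $1-o(1)$, the integer $\bm_x$ has a prime factor in $(z,x_{R_1}]$. The logarithm of its $x_s$-smooth part has mean $O(\log x_s)$. By Markov's inequality, the second condition fails for some $R$ with probability $\ll\sum_s\max(s,R_0)^{-3}\ll R_0^{-2}$. Up to an error $o(1)$ in total variation, the increments $\omega_s-\omega_{s-1}$ for $1\le s\le R_1$ are independent Poisson variables with mean $\theta$, and we treat them as such. Since $\theta<2$, the first condition fails with probability exponentially small in $R_0$.

For the third condition, let $\eta=R^{-1/2}$ and $\psi=\eta+\theta(2^{-\eta}-1)\asymp1/R$. Then $e^{\eta X_s-s\psi}$ is a martingale. Stop it when $X_s$ first reaches a level $b\ge1$, or at time $R$ if that is earlier. The upward steps of $X_s$ are at most $1$, so optional stopping gives
\[1\le e^{\eta(b+1)}\Big(1-(1-e^{-R\psi})\,\Prob\big(\max_{s\le R}X_s<b\big)\Big).\]
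Hence $\Prob(\max_{s\le R}X_s<b)\ll bR^{-1/2}$. We take $b=(2R)^{1/4}$ and sum over the powers of two $R\in[R_0/2,R_1]$. This proves the claim.

Now let $n\in\cB$ be even and regular, with $\omega(n)=k$. Its prime factors above $x_{R_0}$ are among $q_1,\dots,q_J$. For a prime $\ell\mid n$ with $\ell\le x_{R_0}$, let $R=R(\ell)$ be the largest integer $R\le R_1$ with $\ell\le x_R$. Let $s\le R$ be least with $X_s\ge R^{1/4}-1$, and put
\[\cD_\ell=\{d\mid n_s\colon2\mid d,\ \ell^{v_\ell(n)}\mid d,\ P^+(d)>z\},\qquad\mu_\ell=\sum_{d\in\cD_\ell}\rho(d^\circ).\]
Then $\#\cD_\ell\ge2^{k-\omega_s-3}$, and so
\[\mu_\ell\gg\frac{2^{k-\omega_s}}{R^3Le^{-s}}\gg tR^{-3}e^{R^{1/4}}.\]
There are $O(R^3)$ primes $\ell\mid n$ with a given value $R(\ell)=R$. This follows from \eqref{eq:reg} if $R<R_1$, and from $k\ll T$ if $R=R_1$. Therefore
\begin{equation}\label{eq:summu}
\sum_\ell\frac1{\mu_\ell}\ll\frac1t\sum_{R\ge R_0}R^6e^{-R^{1/4}}\ll\frac{J^{-1/4}}t.
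\end{equation}

If $\ell$ is not covered, then $\sum_{d\in\cD_\ell}\Delta(d)=-(1+o(1))\mu_\ell$ by \eqref{eq:circ}. Also $\Delta(d)^2\le\Delta(d)+2\rho(d)$ for $z<d\le x$. So the number of uncovered primes $\ell\le x_{R_0}$ is at most a constant times
\[\sum_\ell\frac1{\mu_\ell^2}\Big(\sum_{d\in\cD_\ell}\Delta(d)\Big)^2\le\sum_{d_1\ne d_2}F(n;d_1,d_2)\Delta(d_1)\Delta(d_2)+\sum_dF(n;d,d)\Delta(d)+\sum_\ell\frac3{\mu_\ell},\]
where $F(n;d_1,d_2)=\sum_\ell\mu_\ell^{-2}1_{d_1,d_2\in\cD_\ell}\ll_t1$. Set $F=0$ for all other $n$. Every medium prime has $R(\ell)=R_1$. Hence a permutation of the medium primes only relabels the sets $\cD_\ell$ and preserves the numbers $\mu_\ell$, so $F$ is stable. By Corollary \ref{cor:Poisson}(i), the first two sums on the right add up to $o(V)$ as $n$ runs up to $x$. The lemma now follows from \eqref{eq:summu}.
\end{proof}

It remains to show that only boundedly many values of $k$ matter.

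\begin{lem}\label{lem:tight}
For fixed $M\ge1$, the number of values $n\le x$ of $\lambda$ with $|\omega(n)-\theta T|>M$ is $\ll(\theta/2)^MV+o(V)$.
\end{lem}

\begin{proof}
For $\omega(n)>\theta T+M$ this follows from \eqref{eq:Nk}, since $1/\theta<\theta/2<1$. Suppose that $\omega(n)<\theta T-M$. After discarding $o(V)$ integers by \eqref{eq:HT} and \eqref{eq:nec}, we may assume that $n\in\cB$, that $P^+(n)>z$ and that $P^+(n)$ is covered. By Corollary \ref{cor:Poisson}(i) with $r=1$, the number of such $n$ is at most
\begin{equation}\label{eq:smallk}
\sum_{k<\theta T-M}\ \sum_{\substack{n\in\cN_k\cap\cB\\P^+(n)>z}}\frac{2^kG(n)}{\log P^+(n)}+o(V).
\end{equation}
The terms with $n\le\sqrt x$ are negligible. For the others we insert $\sum_{p\parallel n,\,p>2}\log p\gg L$, write $n=mp$, and sum over $p\le x/m$. By \eqref{eq:model} and Lemma \ref{lem:model}(i), the inner sum is
\[\ll\frac{2^kx}L\sum_{\substack{m\le x\\ \omega(m)=k-1}}\frac{G(m^\circ)}{m\log\max(z,P^+(m))}\ll\Big(\frac2\theta\Big)^{k-\theta T}V\cdot\E\frac{\bG\,L}{\log\max(z,P^+(\bm_x))}.\]
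We have $\Prob(P^+(\bm_x)\le x^s)\ll s^\theta$ for $z\le x^s\le x$, and $\theta>4/3$. So the last expectation is $O(1)$, by H\"older's inequality with exponents $4$ and $4/3$. Summing over $k$ in \eqref{eq:smallk} completes the proof.
\end{proof}

These three lemmas give our main result.

\begin{thm}\label{thm:lambda}
The limit $H(t)\coloneqq\lim_{J\to\infty}H_J(t)$ exists for all $t>0$, and
\begin{equation}\label{eq:Phi}
\Phi(\xi)\coloneqq\frac{C_\theta}{\Gamma(\theta)\sqrt{2\pi\theta}}\sum_{k\in\Z}\theta^{\xi-k}H(2^{k-\xi})
\end{equation}
is a positive continuous function of period $1$. As $x\to\infty$,
\[V_\lambda(x)=\left(\Phi\left(\frac{\log\log x}{\log2}\right)+o(1)\right)\frac{x}{(\log x)^\beta\sqrt{\log\log x}}.\]
The same formula counts the integers up to $x$ that are least common multiples of shifted primes $p-1$.
\end{thm}

\begin{proof}
Every $t>0$ equals $2^k/L$ along some sequence $x\to\infty$. An integer with a covered prime factor is even. So Lemmas \ref{lem:top} and \ref{lem:cover} show that $H_J(t)\in[0,1]$ is nonincreasing in $J$ and that
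\begin{equation}\label{eq:HJ}
0\le H_J(t)-H(t)\ll(1+1/t)J^{-1/4}.
\end{equation}
Thus $H$ is continuous. Since $\Prob(u_1\le s)\ll s^\theta$, we have
\[H(t)\le H_1(t)\le t\,\E(\bG)\,\E(1/u_1)\ll t.\]
As $1<\theta<2$, the series \eqref{eq:Phi} converges locally uniformly. Hence $\Phi$ is continuous, and it clearly has period $1$.

For fixed $J$ we have $H_J(t)\to\Prob(\bG>0)$ as $t\to\infty$, because $\mathbf w_S\ge1/2$ for $S\ne\emptyset$. Taking $J$ large in \eqref{eq:HJ}, we see that $H(t)>0$ for all large $t$. Therefore $\Phi$ is positive.

By compactness, it suffices to prove the formula along sequences on which the fractional part of $\theta T$ tends to some $\xi\in[0,1]$. Fix $j\in\Z$ and let $k=\lfloor\theta T\rfloor+j$, so that $2^k/L\to t=2^{j-\xi}$. By \eqref{eq:nec} and Lemmas \ref{lem:Nk} and \ref{lem:top}, the values of $\lambda$ make up a proportion at most $H_J(t)+o(1)$ of $\cN_k$. By Lemmas \ref{lem:top} and \ref{lem:cover}, the least common multiples of shifted primes make up a proportion at least $H_J(t)-O_t(J^{-1/4})-o(1)$. Letting $J\to\infty$, we see that both proportions tend to $H(t)$. Now multiply by \eqref{eq:Nk}, sum over $|j|\le M+1$, apply Lemma \ref{lem:tight}, and let $M\to\infty$.
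\end{proof}

\section{Integers divisible by a large shifted prime}\label{S:EW}

The same method gives the density $D(y)$. For $U\ge2$, let $D_U(y)$ be the density of the periodic set of integers divisible by $p-1$ for some $p\in(y,y^U]$. Put $V_y\coloneqq(\log y)^{-\beta}(\log\log y)^{-1/2}$. By \eqref{eq:MPP}, the density $D(y)$ exists and
\begin{equation}\label{eq:DU}
0\le D(y)-D_U(y)\ll U^{-\beta}V_y.
\end{equation}
Let $\phi_U(s)\coloneqq1/(Us)$ for $1/U<s\le1$ and $\phi_U(s)\coloneqq0$ otherwise. Put $\mathbf w^{(U)}\coloneqq\E_\eps\phi_U(\langle\eps,\ba\rangle)$ and
\[\Psi_U(\xi)\coloneqq B_U\sum_{k\in\Z}\theta^{\xi-k}\,\E\Big(1-\exp\big(-2^{k-\xi}\,\bG\,\mathbf w^{(U)}\big)\Big),\qquad B_U\coloneqq\frac{C_\theta(e^\gamma U)^{\theta-1}}{\sqrt{2\pi\theta}}.\]
Since $\mathbf w^{(U)}\le1$, the series converges locally uniformly. So $\Psi_U$ is positive, continuous and $1$-periodic.

\begin{thm}\label{thm:EW}
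As $U\to\infty$, the functions $\Psi_U$ increase uniformly to a positive continuous function $\Psi$ of period $1$. As $y\to\infty$,
\[D(y)=\left(\Psi\left(\frac{\log\log y}{\log2}\right)+o(1)\right)\frac1{(\log y)^\beta\sqrt{\log\log y}}.\]
\end{thm}

\begin{proof}
Put $\xi=\theta\log\log y$. It suffices to prove, for each fixed $U$, that
\begin{equation}\label{eq:DUasy}
D_U(y)=(\Psi_U(\xi)+o(1))V_y.
\end{equation}
Indeed, \eqref{eq:DU} then gives $0\le\Psi_{U'}-\Psi_U\ll U^{-\beta}$ for $U'>U$, and the theorem follows.

Let $Y=y^U$ and $x=Y^{(\log\log Y)^2}$. We apply Section \ref{S:corr} with $W(m)=1_{m\le x}/(2mL)$ and $I=(y-1,Y-1]$. Let $N(m)$ and $\mu(m)$ be as in Corollary \ref{cor:Poisson}(ii), with $f=1$. An integer is counted by $D_U(y)$ exactly when its $Y$-smooth part $m$ has $N(m)\ge1$. The set of $Y$-smooth numbers is stable. By \eqref{eq:model}, the integers with $Y$-smooth part $m$ have density
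\begin{equation}\label{eq:dens}
\frac1m\prod_{\ell\le Y}\Big(1-\frac1\ell\Big)\sim B_UV_y\,\theta^{\xi-\omega(m)}\sqrt{2\pi\theta T}\ \Prob(\bm_Y=m).
\end{equation}
For $m\le x$, the left side is $W(m)$ times a factor of size $O(T^2)$ that is independent of $m$. So the absolute errors in Corollary \ref{cor:Poisson} contribute $o(V_y)$ to the density.

We may discard the $m>x$, by \eqref{eq:HT}, and the $m$ whose squarefull part exceeds $L^2$. Fix $M\ge1$. By \eqref{eq:dens} and Lemma \ref{lem:model}(i), the $m$ with $\omega(m)>\xi+M$ contribute $O_U(\theta^{-M}V_y)$. The remaining $m$ lie in $\cB$ and satisfy $\mu(m)\ll2^{\omega(m)-\xi}G(m^\circ)$. For $\omega(m)<\xi-M$, we bound $1_{N(m)\ge1}$ by $N(m)$ and replace $N(m)$ by $\mu(m)$, using Corollary \ref{cor:Poisson}(i). By \eqref{eq:dens} and Lemma \ref{lem:model}(i), these $m$ contribute $O_U((\theta/2)^MV_y)+o(V_y)$.

Finally, consider the $m$ with $\omega(m)=k$, along a sequence on which $2^{k-\xi}\to t\in(0,\infty)$. By \eqref{eq:dens} and Lemma \ref{lem:model}(ii), their total density is $(1+o(1))B_U\theta^{\xi-k}V_y$. On the stable subset where $G(m^\circ)\le1/\eta$, the mean $\mu(m)$ is bounded, and Corollary \ref{cor:Poisson}(ii) lets us replace $1_{N(m)\ge1}$ by $1-e^{-\mu(m)}$. The complementary subset has relative density $O(\eta)$. The distribution of $\langle\eps,\ba\rangle$ is continuous, so Lemmas \ref{lem:model}(ii) and \ref{lem:cont} show that $\mu(m)$ converges in distribution to $t\,\bG\,\mathbf w^{(U)}$. We let $\eta\to0$, sum over $k$, and let $M\to\infty$, as in the proof of Theorem \ref{thm:lambda}. This gives \eqref{eq:DUasy}.
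\end{proof}

\section{The tail of the distribution of $\omega^*$}\label{S:tail}

In this section we determine how fast $\sum_{k\ge y}\delta_k$ decays. Let $\bn$ be a random formal product of prime powers whose exponents are independent, with $\Prob(\ell^j\mid\bn)=\ell^{-j}$. Summing over the positive integers $d$ that divide $\bn$, put
\[\omega^*(\bn)\coloneqq\sum_{d\mid\bn}\chi(d),\qquad\mathbf M\coloneqq\sum_{d\mid\bn}\rho(d).\]
For fixed $P$, the number of primes $p\le P$ with $p-1\mid n$ is periodic in $n$, and it has the same distribution as the corresponding number for $\bn$. Since $D(P)\to0$, it follows that $\omega^*(\bn)$ is almost surely finite and that $\Prob(\omega^*(\bn)=k)=\delta_k$.

Both $\omega^*(\bn)$ and $\mathbf M$ have infinite mean. Theorem \ref{thm:corr} shows that their difference does not.

\begin{prop}\label{prop:L1}
We have $\E|\omega^*(\bn)-\mathbf M|<\infty$.
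\end{prop}

\begin{proof}
Let $Y_j=\exp(e^j)$, and let $Z_j(m)$ be the sum of $\Delta(d)$ over $d\mid m$ with $Y_{j-1}<P^+(d)\le Y_j$. The number of divisors of $\bn$ with $P^+(d)$ bounded has finite mean. So it suffices to show that $\E|Z_j(\bn)|$ decays exponentially for large $j$.

Take $x=Y_j^{j^2}$, so that $L=j^2e^j$ and $z<Y_{j-1}$. Let $W(m)=1_{m\le x}/(2mL)$. By \eqref{eq:HT}, the $Y_j$-smooth part of $\bn$ exceeds $x$ with probability $O(e^{-cj^2})$. Since $\E Z_j(\bn)^2\ll e^{3j}$, we get
\[\E|Z_j(\bn)|\ll e^{-j}+j^2\sum_mW(m)|Z_j(m)|.\]
For $2<\kappa\le3$, Cauchy--Schwarz and the bound $\sum_mW(m)\tau(m)^2\kappa^{-\omega(m)}\ll L^{4/\kappa-1}$ give
\[\Big(\sum_mW(m)|Z_j(m)|\Big)^2\ll L^{4/\kappa-1}\sum_mW(m)\frac{\kappa^{\omega(m)}}{\tau(m)^2}Z_j(m)^2.\]
Expand the square. By Theorem \ref{thm:corr} with $r=2$, the off-diagonal terms contribute $O(L^{\kappa-3-c_2})$ to the last sum. On the diagonal we use $\kappa^{\omega(m)}/\tau(m)^2\le(\kappa/2)^{\omega(m)}/\tau(m)$ and then $\Delta^2\le\Delta+2\rho$. By Theorem \ref{thm:corr} with $r=1$ and with $\kappa/2$ in place of $\kappa$, the diagonal contributes at most $L^{\kappa/2-2+o(1)}$. Altogether,
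\[\Big(\sum_mW(m)|Z_j(m)|\Big)^2\ll L^{(\kappa-2)^2/\kappa-c_2}+L^{(\kappa-2)(\kappa-4)/(2\kappa)+o(1)}.\]
Since $c_2=1/240$, both exponents are negative for $\kappa=2.05$.
\end{proof}

The tail of $\mathbf M$ comes from Goldie's implicit renewal theorem \cite[Theorem 2.3]{Gol}. We need the following special case. Let $Q>0$ be a random variable such that $\E Q=1$, $\E(Q\log^+Q)<\infty$ and $\log Q$ is nonarithmetic. Let $R,R'\ge0$ be finite random variables with the same law, where $R'$ is independent of $Q$ and $\E|R-QR'|<\infty$. Then
\begin{equation}\label{eq:Goldie}
\lim_{y\to\infty}y\,\Prob(R>y)=\frac{\E(R-QR')}{\E(Q\log Q)}.
\end{equation}

\begin{lem}\label{lem:R}
Let $\Pi$ be a Poisson process on $(1,\infty)$ with intensity $du/u$. For $j=1,2$, put $\bR_j\coloneqq\sum_S(\sum_{u\in S}u)^{-j}$, where $S$ runs over the nonempty finite subsets of $\Pi$. Then $\E\bR_2^2<\infty$ and
\[\Prob(\bR_1>y)\sim\frac{e^{-\gamma}}{(\log4-1)\,y}.\]
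\end{lem}

\begin{proof}
Put $Z(s)=\prod_{u\in\Pi}(1+e^{-su})$, so that $\bR_j=\int_0^\infty s^{j-1}(Z(s)-1)\,ds$. Let $E_1(s)=\int_s^\infty e^{-u}\,du/u$, which equals $-\log s-\gamma+O(s)$ as $s\to0$. Then
\[\E Z(s)=e^{E_1(s)},\qquad\E Z(s)^2=e^{2E_1(s)+E_1(2s)}.\]
Thus $\E(Z(s)-1)^2$ is $O(s^{-3})$ for $s\le1$ and $O(e^{-s})$ for $s\ge1$. Minkowski's inequality gives $\E\bR_2^2<\infty$. Also $\bR_1\le\sum_{i\ge0}e^{-i}2^{\#(\Pi\cap(1,e^{i+1}])}$, which is almost surely finite by the law of large numbers.

Write $Z(s)=A(s)B(s)$, where $A(s)$ is the product over the points $u\le e$. Put
\[Q=A(0)/e,\qquad R'=e\int_0^\infty(B(s)-1)\,ds.\]
By scale invariance, $R'$ has the same law as $\bR_1$, and it is independent of $Q$. We have $Q=2^N/e$, where $N$ is a Poisson variable with mean $1$. Hence $\E Q=1$ and $\E(Q\log Q)=\log4-1$. The variable $\log Q$ is nonarithmetic because $\log2$ is irrational. Next,
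\[\bR_1-QR'=\int_0^\infty\Big(A(s)-1-\big(A(0)-A(s)\big)\big(B(s)-1\big)\Big)ds.\]
Put $g(s)=e^{E_1(s)}-1$. Then $\E(A(s)-1)\ll e^{-s}$, $\E(A(0)-A(s))\ll\min(s,1)$ and $\E(B(s)-1)=g(es)$. So the integral converges absolutely in mean, and
\[\E(\bR_1-QR')=\int_0^\infty\big(g(s)-e\,g(es)\big)\,ds=\lim_{\eta\to0}\int_\eta^{e\eta}g(s)\,ds=e^{-\gamma}.\]
The lemma now follows from \eqref{eq:Goldie}.
\end{proof}

\begin{thm}\label{thm:tail}
As $y\to\infty$, the density of the integers $n$ with $\omega^*(n)\ge y$ satisfies
\[\sum_{k\ge y}\delta_k\sim\frac1{(\log4-1)\,y}.\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:L1}, we have $\Prob(|\omega^*(\bn)-\mathbf M|>\eta y)=o(1/y)$ for each fixed $\eta>0$. So it suffices to prove the same formula for $\Prob(\mathbf M>y)$.

Let $P=y^2$. We couple the prime factors of $\bn$ above $P$ with $\Pi$, in the manner of Arratia \cite{Arr}. The intervals
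\[I_\ell=\Bigg(\prod_{P<p<\ell}\Big(1-\frac1p\Big)^{-1},\ \prod_{P<p\le\ell}\Big(1-\frac1p\Big)^{-1}\Bigg]\qquad(\ell>P)\]
partition $(1,\infty)$, and $\Pi$ meets $I_\ell$ with probability $1/\ell$. We may therefore arrange that $\ell\mid\bn$ exactly when $\Pi$ meets $I_\ell$, and that $\Pi$ is independent of the $P$-smooth part $m$ of $\bn$. By Mertens' theorem, $\log\ell=(1+o(1))u\log P$ uniformly for $u\in I_\ell$.

Outside an event of probability $O(y^{-3/2})$, no interval $I_\ell$ contains two points of $\Pi$, no prime $\ell>P$ divides $\bn$ twice, and $\sum_{\ell\mid\bn,\,\ell>P}1/\ell\le y^{-1/2}$. Assume that these conditions hold. Write each divisor of $\bn$ as $d=d_1d_2$, where $d_1\mid m$ and all prime factors of $d_2$ exceed $P$. Then $\Sg(d)=(1+o(1))\Sg(d_1)$. The numbers $d_2>1$ correspond to the nonempty finite subsets of $\Pi$, and for them
\[\frac1{\log(d+1)}=\frac1{\log d_2}+O\left(\frac{\log2d_1}{(\log d_2)^2}\right).\]
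It follows that
\begin{equation}\label{eq:M}
\mathbf M=(1+o(1))\,\mathbf A\bR_1+O\big(\mathbf B(1+\bR_2)\big),
\end{equation}
where
\[\mathbf A=\frac1{\log P}\sum_{d\mid m}\Sg(d),\qquad\mathbf B=\sum_{d\mid m}\Sg(d)\log2d.\]
These two variables are independent of $\Pi$. By Mertens' theorem,
\[\E\mathbf A=\frac{2C_2}{\log P}\prod_{2<\ell\le P}\frac{\ell-1}{\ell-2}\to e^\gamma.\]
Using $\log2d\ll d^{1/\log P}\log P$ and Euler products, we also find that $\E\mathbf A^2+\E\mathbf B^2\ll(\log y)^{O(1)}$.

By Chebyshev's inequality and Lemma \ref{lem:R}, the error term in \eqref{eq:M} is $O(y^{2/3})$ outside an event of probability $o(1/y)$. Likewise, the event $\mathbf A>y^{2/3}$ has probability $o(1/y)$ and contributes $o(1)$ to $\E\mathbf A$. Conditioning on $\mathbf A$ and applying Lemma \ref{lem:R}, we obtain, for $y'\sim y$,
\[\Prob(\mathbf A\bR_1>y')=\frac{e^{-\gamma}\,\E\mathbf A+o(1)}{(\log4-1)\,y}\sim\frac1{(\log4-1)\,y}.\]
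Together with \eqref{eq:M}, this proves the theorem.
\end{proof}

\section{Concluding remarks}

Theorem \ref{thm:lambda} has consequences that do not involve $\Phi$. It gives
\[V_\lambda(x)\asymp\frac{x}{(\log x)^\beta\sqrt{\log\log x}},\qquad V_\lambda(cx)\sim cV_\lambda(x),\qquad V_\lambda(x^2)\sim2^{-\beta}xV_\lambda(x),\]
where $c>0$ is fixed. It also shows that almost every value of $\lambda$ is taken at a square-free integer.

The periodic factors arise because $\omega(n)$ is an integer, so that $2^{\omega(n)}/\log x$ is confined to a geometric progression. We expect that neither $\Phi$ nor $\Psi$ is constant, but we have not proved this. Our arguments also give no rate of convergence in the three main theorems. Finally, Theorem \ref{thm:tail} suggests that $\delta_k\sim1/((\log4-1)k^2)$. This would follow if $\delta_k$ were eventually monotone, a possibility raised in \cite{FP}, and we leave it open.

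\end{document}
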